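\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=25cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The generalized triangle inequalities\\ for arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the vector valued side lengths of folded polygons for every Coxeter group of finite rank, assuming that the sides have finite stabilizers. They form a convex, locally polyhedral cone given by Schubert calculus, and we describe its facets. This extends the generalized triangle inequalities for Euclidean buildings to $H_3$, $H_4$ and all infinite Coxeter groups. As an application we settle the conjecture of Brown and Kumar on tensor products for symmetrizable Kac--Moody algebras. It always holds for weights with finite stabilizer. In its original form it holds exactly when every proper subdiagram has finite type.
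\end{abstract}

\section{Introduction}

Let $W$ be a Coxeter group with fundamental chamber $\Delta$. If $W$ is the Weyl group of a thick Euclidean building $X$, then segments in $X$ have lengths in $\Delta$, and the $\Delta$-valued distance from a vertex of a polygon folds that polygon into $\Delta$. In a Bruhat--Tits building the folded sides are Hecke paths \cite{KM}: their velocities decrease in the Bruhat order. Such paths also arise in the masures of Kac--Moody groups \cite{GR}. Once integrality conditions are dropped, they make sense for every $W$, and one can ask:

\emph{Which side lengths occur for folded polygons in $\Delta$?}

We write $\Gamma_n(W)$ for the set of tuples $(\lambda_1,\dots,\lambda_n;\nu)$ such that $0$ can be joined to $\nu$ inside $\Delta$ by successive Hecke paths of lengths $\lambda_1,\dots,\lambda_n$ (Section~\ref{sec:folded}). Throughout, $n\ge2$.

For finite Weyl groups the side lengths of polygons were determined by Kapovich, Leeb and Millson \cite{KLM1,KLM2}. Belkale and Kumar \cite{BK} shortened their list of inequalities, and Ressayre \cite{Re1} proved that the shorter list is irredundant. Ramos-Cuevas \cite{RC} and Berenstein and Kapovich \cite{BeK} found the irredundant list for all thick Euclidean buildings of rank 2. The remaining finite irreducible groups, $H_3$ and $H_4$, have no thick buildings, and we know of no earlier description of their cones.

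For the Weyl group of a symmetrizable Kac--Moody algebra, Littelmann's rule turns the question into one about tensor products. Here Brown and Kumar \cite{BrK} proved necessary inequalities and conjectured that a subset of them is sufficient. For two factors they verified this in types $A_1^{(1)}$ and $A_2^{(2)}$, and Ressayre \cite{Re2} proved it in the untwisted affine types. Kumar and Ressayre \cite{KR} showed, also for two factors, that each conjectured inequality defines a facet. They record the general conjecture as open.

Our main result covers all Coxeter groups at once; the precise form is Theorem~\ref{thm:main}. A point of $\Delta$ is \emph{spherical} if its stabilizer is finite.

\begin{thm}\label{thm:intro}
For every Coxeter group $W$ of finite rank, $\Gamma_n(W)$ is a convex cone. Its closure is defined by the inequalities attached to the nonzero Schubert structure constants of $W$. Every solution with $\lambda_1,\dots,\lambda_n$ spherical belongs to $\Gamma_n(W)$, and the cone is polyhedral near such a point. The facets that contain regular points are described recursively by the cones of the maximal parabolic subgroups.
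\end{thm}

For finite $W$ all points are spherical, and we obtain a polyhedral cone with an irredundant system of inequalities. For dihedral groups this is the cone of \cite{RC} (Remark~\ref{rem:rank2}). For Kac--Moody algebras we obtain the following.

\begin{thm}\label{thm:KM}
Let $\mathfrak g$ be a symmetrizable Kac--Moody algebra. Let $\lambda_1,\dots,\lambda_n,\nu$ be dominant integral weights with $\sum\lambda_j-\nu$ in the root lattice. If all $\lambda_j$ are spherical, the following are equivalent.
\begin{enumerate}
\item[(a)] $L(N\nu)\subset L(N\lambda_1)\otimes\dots\otimes L(N\lambda_n)$ for some $N\geq1$.
\item[(b)] For each standard maximal parabolic subgroup $P$, with fundamental coweight $x_P$, we have $\nu(wx_P)\le\sum\lambda_j(u_jx_P)$ whenever the Schubert class of $w$ has coefficient $1$ in the Belkale--Kumar product of the classes of $u_1,\dots,u_n$ in $H^*(G/P)$.
\end{enumerate}
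Brown and Kumar conjectured this equivalence for indecomposable $\mathfrak g$, assuming only that no $\lambda_j$ is $W$-invariant. That conjecture is true for $\mathfrak g$ if and only if every proper subdiagram of its Dynkin diagram has finite type.
\end{thm}

In particular the conjecture holds for all affine algebras, twisted or not, and for all strictly hyperbolic ones.

We follow the inductive strategy of Ressayre \cite{Re2}: the boundary of the cone defined by the inequalities is reached from groups of smaller rank, and convexity fills in the rest. Three ingredients make this work in general. The first is a quadratic estimate which bounds the length of the inequalities that matter near a spherical point (Proposition~\ref{prop:local}). The second is a construction of polygons along unbounded edges of the cone (Proposition~\ref{prop:ray}), which does the work of the Virasoro algebra in the affine case. The third is a localization formula for a volume of the space of triangles (Section~\ref{sec:volume}). It replaces intersection theory on flag varieties, and it also computes the structure constant of each facet.

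\section{Preliminaries}

\subsection{Coxeter groups}

We refer to \cite{BB,Kac,Vi} for the standard facts in this subsection. Let $V$ be a finite dimensional real vector space with a nondegenerate symmetric form. Let $\alpha_s$, $s\in S$, be linearly independent vectors with $(\alpha_s,\alpha_s)>0$. Put $\alpha^\vee=2\alpha/(\alpha,\alpha)$ and $a_{st}=(\alpha_s^\vee,\alpha_t)$. We assume one of the following:
\begin{enumerate}
\item[(I)] $(a_{st})$ is a generalized Cartan matrix;
\item[(II)] $a_{st}=-2\cos(\pi/m_{st})$ for a Coxeter matrix $(m_{st})$.
\end{enumerate}
The reflections in the $\alpha_s$ generate a Coxeter system $(W,S)$. Case (I) includes all symmetrizable Kac--Moody algebras, and case (II) includes all Coxeter systems of finite rank.

Let $\Phi$ be the set of roots $w\alpha_s$. Let $Q$ be their real span and $Q_+$ the convex cone generated by the $\alpha_s$. Choose $\omega_s\in V$ with $(\omega_s,\alpha_t)=\delta_{st}$, and put $\rho=\sum\omega_s$. We write $(-1)^w$ for $(-1)^{\ell(w)}$ and set $\Phi(w)=\{\alpha>0:w\alpha<0\}$.

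The chamber is $\Delta=\{v:(v,\alpha_s)\ge0\text{ for all }s\}$, and its interior points are called \emph{regular}. The Tits cone $\cT=W\Delta$ is convex, and $\theta:\cT\to\Delta$ denotes the quotient map. The interior $\cT^\circ$ consists of the points with finite stabilizer, and $W$ acts properly on it. For the Bruhat order we have
\begin{equation}\label{eq:mono}
x\le y,\ \ \lambda,\mu\in\Delta\quad\Longrightarrow\quad x\mu-y\mu\in Q_+,\quad(\lambda,y\mu)\le(\lambda,x\mu).
\end{equation}

For $J\subset S$, the subgroup $W_J$ acts on the same space $V$ and has its own $\Phi_J$, $Q_J$ and $\Delta_J$. If $W_J$ is finite, the form is positive definite on $Q_J$. We denote by $W^J$ the set of minimal representatives of $W/W_J$, and by $u^J$ the representative of $u$. If $u\in W^J$, then $u^{-1}\Delta\subset\Delta_J$.

\begin{lem}\label{lem:proper}
If $K\subset\cT^\circ$ is compact, then $\max_{\lambda,\nu\in K}(\lambda,z\nu)\to-\infty$ as $\ell(z)\to\infty$.
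\end{lem}
\begin{proof}
Choose $\epsilon>0$ with $K-\epsilon\rho\subset\cT^\circ$, and write
$$(\lambda,z\nu)=(\lambda-\epsilon\rho,z\nu)+\epsilon(\rho,z(\nu-\epsilon\rho))+\epsilon^2(\rho,z\rho).$$
The first two terms are bounded above, because $(p,zq)\le(\theta p,\theta q)$ for $p,q\in\cT$. For a reduced word $z=s_1\cdots s_k$ we have $\rho-z\rho=\sum(\rho,\alpha_{s_i}^\vee)\beta_i$, where the $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$ are positive roots. Every positive root has height $(\beta,\rho)\ge1$, so $(\rho,z\rho)\to-\infty$.
\end{proof}

\subsection{Schubert calculus}

We use the nil-Hecke ring of Kostant and Kumar \cite{KK}; see \cite{BR} for general Coxeter groups. Let $A=\operatorname{Sym}(V)$, with augmentation ideal $A_+$. An element of the twisted group algebra of $W$ over the fraction field of $A$ is a finite sum $D=\sum_y D_y\,y$, and the product is determined by $yq=y(q)y$.

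The elements $\partial_s=\alpha_s^{-1}(1-s)$ have square zero and satisfy the braid relations. Their reduced products $\partial_w$ are supported on $\{y\le w\}$. They form a left $A$-basis of a subring $\cN$ containing $A$ and $W$. For $\mu\in V$ one has the Chevalley formula
\begin{equation}\label{eq:chev}
\partial_x\,\mu=(x\mu)\,\partial_x+\sum_{\beta>0,\ \ell(xs_\beta)=\ell(x)-1}(\mu,\beta^\vee)\,\partial_{xs_\beta}.
\end{equation}
The anti-automorphism $\iota(qy)=(-1)^yy^{-1}q$ fixes each $\partial_s$, so it preserves $\cN$.

For a function $f:W\to A$ put $f(D)=\sum D_yf(y)$. The functions with $f(\cN)\subset A$ form a ring $Z$ under pointwise multiplication. Define $\sigma_u\in Z$ by $\sigma_u(\partial_w)=\delta_{uw}$, so that $y=\sum_u\sigma_u(y)\partial_u$. For $f\in Z$ and $D\in\cN$, the element
$$f\cap D=\sum_y f(y)D_y\,y$$
lies in $\cN$, since $\sigma_u(f\cap D)=(\sigma_uf)(D)\in A$ for all $u$.

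The identity $ys=y-(y\alpha_s)y\partial_s$ shows that $\sigma_u$ is right $W_J$-invariant for $u\in W^J$. It also gives Billey's formula: if $y=s_1\cdots s_k$ is reduced and the $\beta_i$ are as above, then $\sigma_u(y)$ is the sum of the products $\prod(-\beta_i)$ over the reduced subwords for $u$. Hence $\sigma_u(y)=0$ unless $y\ge u$. Moreover
\begin{equation}\label{eq:billey}
u^{-1}(\sigma_u(u))=\Pi_u:=\prod_{\alpha\in\Phi(u)}\alpha,\qquad \sigma_u(y)=(-1)^u\,y\big(\sigma_{u^{-1}}(y^{-1})\big),
\end{equation}
where the second formula follows by reversing the word.

The group $W$ acts on $Z$ by $(g\cdot f)(D)=g(f(g^{-1}D))$. The set $Z_+=\{f:f(\cN)\subset A_+\}$ is an ideal. Since $s=1-\alpha_s\partial_s$, we have
\begin{equation}\label{eq:trivial}
gD-D\in A_+\cN,\qquad g\cdot f-f\in Z_+ .
\end{equation}
The images of the $\sigma_u$ form a basis of a graded subalgebra $H$ of $Z/Z_+$. In $H$ we write
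$$\sigma_{u_1}\cdots\sigma_{u_n}=\sum_w c^w_{u_1\dots u_n}\sigma_w .$$
Thus $c^w_{u_1\dots u_n}=(\sigma_{u_1}\cdots\sigma_{u_n})(\partial_w)$ if $\ell(w)=\sum\ell(u_j)$, and it is zero otherwise. In case (I) these are the structure constants of the cohomology of the flag variety.

\section{The set of functionals $\cL_n$}

An \emph{index} is a tuple $\tau=(s;u_1,\dots,u_n;w)$ such that $u_j,w\in W^J$ for $J=S\setminus\{s\}$ and $\ell(w)=\sum\ell(u_j)$. We call $\ell(w)$ its \emph{length}. We attach to it the numbers
$$c(\tau)=c^w_{u_1\dots u_n},\qquad m(\tau)=\frac{\prod_j\prod_{\alpha\in\Phi(u_j)}(\alpha,\omega_s)}{\prod_{\alpha\in\Phi(w)}(\alpha,\omega_s)}>0 .$$
Let $E_n=E_n(W)$ be the space of all $p=(\lambda_1,\dots,\lambda_n;\nu)\in V^{n+1}$ with $\sum\lambda_j-\nu\in Q$. We call $p\in\Delta^{n+1}$ regular, or spherical, if all its entries are. Put
$$L_\tau(p)=\sum_j(\lambda_j,u_j\omega_s)-(\nu,w\omega_s),\qquad \tau^{-1}p=(u_1^{-1}\lambda_1,\dots,u_n^{-1}\lambda_n;w^{-1}\nu).$$
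The map $\tau^{-1}$ identifies the hyperplane $\{L_\tau=0\}$ of $E_n$ with $E_n(W_J)$. Let $\cL_n$ be the set of indices with $c(\tau)\ne0$, and let
$$C_n=C_n(W)=\{p\in\Delta^{n+1}\cap E_n:\ L_\tau(p)\ge0\text{ for all }\tau\in\cL_n\}.$$
We write $C_n^N$ for the polyhedral cone defined in the same way by the indices of length at most $N$.

For Kac--Moody groups, part (2) of the next lemma is the multiplicativity property proved in \cite{Re2}.

\begin{lem}\label{lem:schubert}
Let $J\subset S$.
\begin{enumerate}
\item If $c^w_{u_1\dots u_n}\ne0$, there are $y_j,z\in W^J$ with $y_j\ge u_j^J$, $z\le w^J$ and $c^z_{y_1\dots y_n}\ne0$.
\item If $u_j,w\in W^J$, $\ell(w)=\sum\ell(u_j)$ and $a_j,b\in W_J$, then $c^{wb}_{u_1a_1\dots u_na_n}=c^w_{u_1\dots u_n}c^b_{a_1\dots a_n}$.
\end{enumerate}
\end{lem}
\begin{proof}
By supports, $\sigma_w$ occurs in an element of $\sigma_uH$ only if $w\ge u$. A right $W_J$-invariant function vanishes on $\partial_w$ for $w\notin W^J$. So the $\sigma_y$ with $y\in W^J$ span a subalgebra $H^J$.

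For $y\in W^J$ and $b\in W_J$, right invariance gives $\sigma_y\cap(\partial_y\partial_b)=(\sigma_y\cap\partial_y)\partial_b=y\partial_b$. By \eqref{eq:trivial}, for $a\in W_J$ we therefore have in $H$
$$\sigma_y\sigma_a\in\sigma_{ya}+\operatorname{span}\{\sigma_v:v^J>y\}.$$
Descending induction on $u^J$ in each degree gives $\sigma_u\in\sum\sigma_yH$, where $y\in W^J$ and $y\ge u^J$. Multiplying these relations for $u_1,\dots,u_n$ proves (1).

It also follows that $H_k=\operatorname{span}\{\sigma_v:\ell(v^J)\ge k\}$ is the ideal generated by the part of $H^J$ of degree at least $k$. So $H_kH_l\subset H_{k+l}$, and $H/H_1$ is the algebra $H$ of $W_J$. Modulo $H_{\ell(w)+1}$ we obtain
$$\prod\sigma_{u_ja_j}\equiv\prod\sigma_{u_j}\prod\sigma_{a_j}\equiv\sum_{z\in W^J,\ b\in W_J}c^z_{u_1\dots u_n}c^b_{a_1\dots a_n}\sigma_{zb},$$
which proves (2).
\end{proof}

\begin{cor}\label{cor:ineq}
\begin{enumerate}
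\item If $p\in C_n^N$, then $\sum u_j^{-1}\lambda_j-w^{-1}\nu\in Q_+$ for all $u_j,w\in W$ with $c^w_{u_1\dots u_n}\ne0$ and $\ell(w)\le N$.
\item If $p\in C_n$, $\tau\in\cL_n$ and $L_\tau(p)=0$, then $\tau^{-1}p\in C_n(W_J)$.
\item If $p\in C_n$ and $\lambda_1$ is spherical, then so is $\nu$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), pair with each $\omega_s$ and use Lemma~\ref{lem:schubert}(1) and \eqref{eq:mono}. For (2), apply (1) to the tuples $(u_ja_j;wb)$ of Lemma~\ref{lem:schubert}(2). For (3), apply (1) to $(w,1,\dots,1;w)$. It shows that $(w^{-1}\lambda_1,\rho)$ is bounded below on the stabilizer of $\nu$, which is then finite by Lemma~\ref{lem:proper}.
\end{proof}

Local polyhedrality was proved for untwisted affine groups in \cite{Re2}, and it is stated in \cite{KR} for Kac--Moody groups as a consequence of the theorem on facets. We give a direct argument that applies to all $W$.

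\begin{prop}\label{prop:local}
Let $K\subset\Delta^{n+1}\cap E_n$ be a compact convex set of spherical points which meets $C_n$. Then $C_n\cap K=C_n^{N_0}\cap K$ for some $N_0$.
\end{prop}
\begin{proof}
Let $p\in C_n^N\cap K$, and let $\tau\in\cL_n$ have length at most $N$ and satisfy $L_\tau(p)=0$. We bound the length of $\tau$ in terms of $K$ alone.

Write $\tau^{-1}p=(\lambda_1',\dots,\lambda_n';\nu')\in\Delta_J^{n+1}$. By Corollary~\ref{cor:ineq}(1), $\gamma=\sum\lambda_j'-\nu'$ lies in $Q_+\cap Q_J$. Put $\lambda=\sum\lambda_j$ and $d_{ij}=(\lambda_i,\lambda_j)-(\lambda_i',\lambda_j')$. Then
$$B:=(\lambda,\lambda)-(\nu,\nu)=\sum_{i,j}d_{ij}+\sum_j(\gamma,\lambda_j')+(\gamma,\nu').$$
Every term on the right is nonnegative, the $d_{ij}$ by \eqref{eq:mono}. Hence
$$(\lambda_j,u_jw^{-1}\nu)=(\lambda_j',\nu')=(\lambda_j,\lambda)-\sum_id_{ij}-(\gamma,\lambda_j')\ \ge\ (\lambda_j,\lambda)-B .$$
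The last expression is bounded on $K$. Lemma~\ref{lem:proper} gives $M=M(K)$ such that
$$\ell(w)-\ell(u_j)\le\ell(u_jw^{-1})\le M\quad\text{for all }j.$$
Summing over $j$ yields $(n-1)\ell(w)\le nM$. So $\ell(w)\le N_0:=2M$.

Now let $p_0\in C_n\cap K$ and $p_1\in C_n^{N_0}\cap K$, and suppose $p_1\notin C_n^N$ for some $N$. At the last point of the segment $p_0p_1$ in $C_n^N$, some $L_\tau$ of length at most $N$ vanishes and then becomes negative. Thus $L_\tau(p_1)<0$, although $\tau$ has length at most $N_0$. This is a contradiction.
\end{proof}

\section{Polygons}

\subsection{Folded polygons}\label{sec:folded}

For $\mu\in\Delta$, order the orbit $W\mu$ by declaring $x\mu\succeq y\mu$ when $x\ge y$. This order is generated by the relations $v\succ s_\alpha v$ for positive roots $\alpha$ with $(v,\alpha)<0$. A \emph{Hecke path of length $\mu$} is a piecewise linear path $[0,1]\to V$ whose finitely many successive velocities lie in $W\mu$ and decrease in this order.

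A \emph{folded polygon} with side lengths $(\lambda_1,\dots,\lambda_n;\nu)\in\Delta^{n+1}$ consists of vertices $\nu_1=\lambda_1,\nu_2,\dots,\nu_n=\nu$ and, for $2\le j\le n$, a Hecke path of length $\lambda_j$ from $\nu_{j-1}$ to $\nu_j$ contained in $\Delta$. The two other sides are the segments from $0$ to $\lambda_1$ and to $\nu$. The set of these side lengths is $\Gamma_n=\Gamma_n(W)$. It lies in $E_n$ and contains $(\lambda_1,\dots,\lambda_n;\sum\lambda_j)$ for all $\lambda_j\in\Delta$.

The following is a version for Hecke paths of the folding argument behind Littelmann's proof of the PRV conjecture \cite{Li1}.

\begin{lem}\label{lem:fold}
Let $\pi$ be a Hecke path for $W_J$ in $\Delta_J\cap\cT^\circ$, with velocities in $W\mu$. Then $\theta\circ\pi$ is a Hecke path of length $\mu$ for $W$. Consequently, if $p\in\Delta^{n+1}$, $\lambda_1$ is spherical and $\tau^{-1}p\in\Gamma_n(W_J)$ for an index $\tau$, then $p\in\Gamma_n(W)$.
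\end{lem}
\begin{proof}
The walls are locally finite in $\cT^\circ$, so $\theta\circ\pi$ is piecewise linear. Let $v,v'$ be the incoming and outgoing velocities of $\pi$ at a point $y$. Choose $g\in W$ with $y\in g^{-1}\Delta\subset\Delta_J$. Then $g$ sends the positive roots of $W_J$ to positive roots, so $gv\succeq gv'$.

Let $W_I$ be the finite stabilizer of $gy$. The incoming velocity of $\theta\circ\pi$ is the element of $W_Igv$ in $-\Delta_I$, which is the largest one. The outgoing velocity is the element of $W_Igv'$ in $\Delta_I$, which is the smallest one. This proves the first claim. For the second, the Hecke paths of the $W_J$-polygon lie in $u_1^{-1}\lambda_1+\cT\subset\cT^\circ$, and we apply $\theta$ to them.
\end{proof}

\subsection{Adding polygons}

In this subsection paths are piecewise linear and start at $0$. Put
$$\eps_s(\pi)=-\min_t(\pi(t),\alpha_s^\vee),\qquad (P_s\pi)(t)=\pi(t)-\min_{t'\le t}(\pi(t'),\alpha_s^\vee)\,\alpha_s .$$
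The map $\pi\mapsto(P_s\pi,\eps_s(\pi))$ is a bijection onto the set of pairs $(\eta,a)$ with $\eps_s(\eta)=0$ and $0\le a\le(\eta(1),\alpha_s^\vee)$ \cite[Proposition 3.2]{BBO}.

For a vector $v$, let $v^+$ and $v^-$ be the elements of $\{v,sv\}$ that pair nonnegatively and nonpositively with $\alpha_s$. By the lifting property of the Bruhat order, both maps $v\mapsto v^\pm$ preserve $\succeq$.

\begin{lem}\label{lem:pitman}
A path $\pi$ is a Hecke path of length $\mu$ if and only if $P_s\pi$ is.
\end{lem}
\begin{proof}
At each time the velocities of the two paths are equal or differ by $s$. They are equal near a time at which $(\pi,\alpha_s^\vee)$ exceeds its running minimum. At any other time, let $v,v_1$ be the incoming and outgoing velocities of $\pi$. Then $v=v^-$, and $P_s\pi$ leaves with velocity $v_1^+$. The condition for $\pi$ thus has the form $v^-\succeq v_1^\pm$, and the condition for $P_s\pi$ has the form $v^\pm\succeq v_1^+$. By the lifting property, each is equivalent to $v^-\succeq v_1^+$.
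\end{proof}

A word $\mathbf s=(s_1,\dots,s_q)$ \emph{straightens} $\pi$ if $P_{s_q}\cdots P_{s_1}\pi$ is a segment $t\mapsto t\mu$ with $\mu\in\Delta$. Then $\pi$ is a Hecke path of length $\mu$. Its \emph{string} is the sequence $a_k=\eps_{s_k}(P_{s_{k-1}}\cdots P_{s_1}\pi)$, and $\pi(1)=\mu-\sum a_k\alpha_{s_k}$.

The operator $P_s$ replaces the initial velocity $v$ by $v^+$. So whether $\mathbf s$ straightens a Hecke path depends only on its initial velocity $x\mu$, and it does so if it contains a reduced word for $x$ as a subword. In particular, any two Hecke paths are straightened by a common word.

\begin{lem}\label{lem:add}
Let $\mathbf s$ straighten Hecke paths $\pi,\pi'$ of lengths $\mu,\mu'$, with strings $a,a'$. Then $\mathbf s$ straightens a Hecke path $\pi''$ of length $\mu+\mu'$ with string $a+a'$ and with $\eps_s(\pi'')\le\eps_s(\pi)+\eps_s(\pi')$ for all $s$.
\end{lem}
\begin{proof}
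\emph{Case (I).} We use the known fact that strings behave like a valuation, cf.\ \cite{Kav}. Suppose first that $\mu,\mu'$ are integral and $\pi,\pi'$ are Lakshmibai--Seshadri (LS) paths. The LS paths of shape $\mu$ are Hecke paths, they form the crystal of $L(\mu)$, and $P_s$ acts on them as the maximal power of the raising operator \cite{Li2,Ka2}. The upper global basis $(v_\eta)$ of $L(\mu)$ is a weight basis indexed by these paths. For $k=\eps_s(\eta)$ it satisfies $e_s^{k+1}v_\eta=0$, and $e_s^kv_\eta$ is a nonzero multiple of $v_{P_s\eta}$ \cite[Section 5]{Ka1}.

For a nonzero vector $v$, let $\eps_s(v)$ be the largest $k$ with $e_s^kv\ne0$. Define the string of $v$ by applying maximal powers of $e_{s_1},e_{s_2},\dots$ in turn. Since $\eta$ is determined by $P_s\eta$ and $\eps_s(\eta)$, no cancellation occurs. Thus $\eps_s(v)$ is the maximum of $\eps_s(\eta)$ over the $v_\eta$ occurring in $v$, and one of these $\eta$ has the same string as $v$.

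Let $v$ be the image of $v_\pi\otimes v_{\pi'}$ under the projection onto $L(\mu+\mu')$. By the Leibniz rule, applying the operators $e_{s_k}^{a_k+a_k'}$ in turn gives a nonzero highest weight vector, while one more power at any stage gives zero. So $v$ has string $a+a'$. The same rule gives $\eps_s(v)\le\eps_s(\pi)+\eps_s(\pi')$. We take for $\pi''$ a path occurring in $v$ with this string.

For general $\pi,\pi'$, approximate the break times and the coordinates $(\mu,\alpha_s^\vee)$, $(\mu',\alpha_s^\vee)$ by rational numbers, keeping zero coordinates zero. After dilation by a suitable integer the paths become LS paths, so the lemma holds for the approximations. The resulting paths $\pi''$ have velocities $x(\mu+\mu')$ with $\ell(x)\le q$, so a subsequence converges to a Hecke path. The limit has the required properties, because $P_s$ and $\eps_s$ are continuous.

\emph{Case (II).} We unfold the diagram as in \cite{Cr}; for finite groups this method is applied to paths in \cite{BBO}. Let $F=\prod\{1,\dots,m_{st}-1\}$, the product being over the pairs $\{s,t\}$ with $2\le m_{st}<\infty$. For $f\in F$ put $d_f=\prod\sin(\pi f_{st}/m_{st})>0$. Let $M_{st}$ be the $F\times F$ matrix which is the adjacency matrix of the path graph on the factor $\{s,t\}$ and the identity on the other factors. If $m_{st}=\infty$, put $M_{st}=2\,\mathrm{Id}$. In all cases $M_{st}d=-a_{st}d$.

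The matrix on $S\times F$ with diagonal blocks $2\,\mathrm{Id}$ and off-diagonal blocks $-M_{st}$ is a symmetric generalized Cartan matrix. Realize it in a space $\tilde V$. Since $M_{st}d=-a_{st}d$, there is a linear map $j:V\to\tilde V$ with
$$j\alpha_s=\sum_fd_f\alpha_{s,f},\qquad(jv,\alpha_{s,f}^\vee)=d_f(v,\alpha_s^\vee).$$
For fixed $s$ the roots $\alpha_{s,f}$ are orthogonal. Hence $\eps_{s,f}(j\eta)=d_f\eps_s(\eta)$ and $\prod_fP_{s,f}(j\eta)=jP_s\eta$ for every path $\eta$ in $V$.

Replace each letter $s$ of $\mathbf s$ by the list of all $(s,f)$. The new word straightens $j\pi$ and $j\pi'$. Case (I) gives a path $\tilde\pi$ of length $j(\mu+\mu')$ with string $(d_f(a_k+a_k'))_{k,f}$. Start from the straight segment and undo the operators one block at a time, using the bijection recalled at the beginning of this subsection. By existence in $V$ and uniqueness in $\tilde V$, each path obtained is the image under $j$ of a path in $V$. Thus $\tilde\pi=j\pi''$, where $\pi''$ is straightened by $\mathbf s$ to $t(\mu+\mu')$ with string $a+a'$. The bounds on $\eps_{s,f}(\tilde\pi)$ give those on $\eps_s(\pi'')$.
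\end{proof}

\begin{cor}\label{cor:convex}
$\Gamma_n$ is a convex cone.
\end{cor}
\begin{proof}
It is invariant under dilations. A path $\lambda+\pi$ lies in $\Delta$ if and only if $\eps_s(\pi)\le(\lambda,\alpha_s^\vee)$ for all $s$. In Lemma~\ref{lem:add} we have $\pi''(1)=\pi(1)+\pi'(1)$. So two polygons can be added side by side.
\end{proof}

\subsection{Moving a vertex along a ray}

\begin{prop}\label{prop:ray}
Let $W$ be infinite and irreducible, and let $W_I$ be finite with $|I|=|S|-1$. Let $\beta\in Q_+\cap(-\Delta)$ be nonzero and orthogonal to $Q_I$. If $(\lambda_1,\dots,\lambda_n;\nu)\in\Gamma_n$ and $\lambda_1,\lambda_2$ are spherical, then $(\lambda_1,\dots,\lambda_n;\nu-\beta)\in\Gamma_n$.
\end{prop}
\begin{proof}
Write $\lambda=\lambda_1$ and $\mu=\lambda_2$. The side starting at $\lambda$ has some velocity $x\mu$ during an interval $[0,t_0]$. We shall construct a path in $\Delta$ from $\lambda$ to $\lambda+Tx\mu-\beta$ which takes time $T<t_0$ and has decreasing velocities $\succeq x\mu$. Since $-\beta\in\Delta$, we can then continue with the rest of the given polygon translated by $-\beta$.

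Let $b$ be a Coxeter element. All powers of its reduced word are reduced \cite{Sp}. Left multiplication by a generator adds or deletes one letter of a reduced word. Therefore
\begin{equation}\label{eq:cofinal}
gb^k\ge y\quad\text{whenever }k\ge\ell(g)+\ell(y).
\end{equation}
For a root $\alpha$ we have $(\mu,s_\alpha\mu)=(\mu,\mu)-\frac12(\alpha,\alpha)(\mu,\alpha^\vee)^2$. By Lemma~\ref{lem:proper}, only finitely many roots have $|(\mu,\alpha^\vee)|$ below a given bound. An element of $W$ is determined by its action on the simple roots, so $M_k=\max_s|(b^k\mu,\alpha_s^\vee)|$ tends to infinity. We restrict $k$ to a subsequence along which the linear forms $(b^k\mu,\cdot)/M_k$ converge on $Q$. Their limit $(\xi,\cdot)$ is nonzero on $Q$.

Let $\pr:V\to Q_I$ be the orthogonal projection. The set $\pr(W\xi)$ spans $Q_I$. Otherwise its orthogonal complement in $Q_I$, being $W_I$-invariant, would contain a simple root $\alpha$. Then $\xi$ would be orthogonal to $W\alpha$, which spans $Q$ by irreducibility. Choose a finite union $\{g_1,\dots,g_r\}$ of cosets $W_Ig$ such that the vectors $\pr(g_i\xi)$ span $Q_I$. Their sum is $W_I$-invariant, hence zero. So $0$ is an interior point of their convex hull.

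The set
$$K=\{\lambda+tx\mu-\gamma:\ 0\le t\le t_0,\ \gamma\in Q_+,\ \beta-\gamma\in Q_+\}\cap(\lambda+\overline{\cT})$$
is compact and lies in $\cT^\circ$. Thus $\Omega=\{g\in W:gK\cap\Delta\ne\emptyset\}$ is finite, and it contains $1$. Put $z_i=g_ib^{k_i}$, choosing $k_r,k_{r-1},\dots,k_1$ successively very large. By \eqref{eq:cofinal} we can arrange that all elements of $\Omega z_r$ are $\ge x$, and that all elements of $\Omega z_i$ are $\ge$ all elements of $\Omega z_{i+1}$.

The vectors $v_i=x\mu-z_i\mu$ lie in $Q_+$. Their heights $(v_i,\rho)$ are as large as we wish, and $\pr(v_i)/M_{k_i}$ is as close as we wish to $-\pr(g_i\xi)$. So there are $t_i>0$ with $\pr(\sum t_iv_i)=0$. The line $Q\cap Q_I^\perp$ is spanned by $\beta$. After rescaling we therefore have $\sum t_iv_i=\beta$, and $T=\sum t_i<t_0$ because the heights are large.

Start at $\lambda$ and move with velocity $z_i\mu$ for time $t_i$, for $i=1,\dots,r$. This path stays in $K$ and ends at $\lambda+Tx\mu-\beta\in\Delta$. Apply $\theta$. On the $i$-th piece the new velocities lie in $\Omega z_i\mu$, and they decrease by Lemma~\ref{lem:fold} with $J=\emptyset$. By the choice of the $k_i$, they also decrease from one piece to the next and remain $\succeq x\mu$.
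\end{proof}

\section{A volume for triangles}\label{sec:volume}

\subsection{Positivity}

Consider the distributions on $V$ supported in a set of the form $K+Q_+$ with $K$ compact. They form a ring under convolution, in which the smooth functions form an ideal. Let $e^v$ be the point mass at $v$. We embed $A$ in this ring by $v\mapsto\frac d{dt}e^{tv}|_{t=0}$. A positive root $\alpha$ has the inverse $-\int_0^\infty e^{t\alpha}dt$. So the elements of $A[1/\Phi]$ are distributions supported in $Q_+$.

If $T$ has compact support, then so has $\partial_sT=\alpha_s^{-1}(T-sT)$, because $T-sT$ annihilates functions that are constant in the direction $\alpha_s$. Thus $\cN$ acts on compactly supported distributions. We also need the following fact.
\begin{quote}
($*$) If $T$ has compact support, $\alpha$ is a root, and $\alpha T$ is supported in a closed convex set, then $T$ is supported in that set.
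\end{quote}
Indeed, outside the set $T$ is locally constant in the direction $\alpha$, and from each outside point one of the two rays parallel to $\alpha$ misses the set.

Call a folded triangle with side lengths $(\lambda,\mu;\nu)$ \emph{generic} if $\mu,\nu$ are regular and its velocities are $x_k\mu,\dots,x_0\mu$ for a saturated Bruhat chain $x=x_k>\dots>x_0=1$. The side lengths of generic triangles are dense in $\Gamma_2$. To see this, translate the Hecke path by $\epsilon\rho$ into the open chamber, perturb $\mu$, and insert the missing velocities for short times.

Fix a generic triangle. Let $\varphi\ge0$ be smooth, with compact support in the interior of $\Delta$ and with $\varphi(\nu)>0$. Put $\psi(v)=\varphi(-v)$. The sum below is a continuous form of the Brauer--Klimyk formula; for finite groups compare \cite{BBO}.

\begin{lem}\label{lem:positive}
The number $h=\sum_{z\in W}(-1)^z\big(e^\lambda\cdot\partial_xe^\mu\cdot z\psi\big)(0)$ is positive.
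\end{lem}
\begin{proof}
By Lemma~\ref{lem:proper}, the sum $\tilde\varphi=\sum(-1)^zz\varphi$ is locally finite on $V$. It is anti-invariant and equals $\varphi$ on $\Delta$. Put
$$h_y(r,v)=\langle e^v\,\partial_ye^{r\mu},\tilde\varphi\rangle,$$
so that $h=h_x(1,\lambda)$. For $v\in\Delta$ and $r\ge0$ we have $h_1(r,v)=\varphi(v+r\mu)\ge0$.

Let $y\ne1$, and let $t^*\le r$ be maximal with $v+t^*y\mu\in\Delta$. We claim that $h_y(r-t^*,v+t^*y\mu)=0$. If $t^*=r$, this holds because $\partial_ye^0=0$. Otherwise $v+t^*y\mu$ is fixed by some $s$ with $(y\mu,\alpha_s)<0$. Then $sy<y$, so $s\partial_y=\partial_y$, and we are pairing an $s$-invariant distribution with $\tilde\varphi$.

Differentiating $h_y(r-t,v+ty\mu)$ in $t$ and using \eqref{eq:chev}, we obtain
$$h_y(r,v)=\int_0^{t^*}\sum_{\beta>0,\ \ell(ys_\beta)=\ell(y)-1}(\mu,\beta^\vee)\,h_{ys_\beta}(r-t,v+ty\mu)\,dt .$$
By induction on length, all $h_y(r,v)$ are nonnegative. Now follow the Hecke path of our triangle backwards from $\nu$. By induction on $i$ and continuity, $h_{x_i}(r,v)>0$ when $v$ is the initial point of the piece with velocity $x_i\mu$ and $r$ is the time remaining there. For $i=k$ this is the assertion.
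\end{proof}

\subsection{Localization}

The support argument below is modelled on the description of the cohomology of symplectic quotients by Tolman and Weitsman \cite{TW}.

Let either $J=S$ and $\omega=0$, or $J=S\setminus\{s\}$ and $\omega=\omega_s$. Fix a generic triangle for $W_J$ with side lengths $(\lambda,\mu;\nu)$. Take $x\in W_J$, $\varphi$, $\psi$ and $h>0$ as above, for the group $W_J$. Let $u,v,w,g_1,g_2,g_3\in W$, and assume $d=\ell(u)+\ell(v)-\ell(w)\le0$. For $a,z\in W_J$ and $y\in W$ put
$$F_y(a,z)=(g_1\cdot\sigma_u)(y)\ \ (ag_2\cdot\sigma_v)(y)\ \ (zg_3\partial_w)_y .$$
This vanishes unless
\begin{equation}\label{eq:support}
g_1^{-1}y\ge u,\qquad g_2^{-1}a^{-1}y\ge v,\qquad g_3^{-1}z^{-1}y\le w .
\end{equation}
The sum $\sum_yF_y(a,z)$ is a homogeneous polynomial of degree $d$. By \eqref{eq:trivial} it equals $c^w_{uv}$, which is zero if $d<0$.

Substitute $\xi\mapsto\xi+(\xi,\omega)\zeta$ for $\xi\in V$, expand in powers of $1/\zeta$, and take the coefficient of $\zeta^d$. This defines a map $\kappa:A[1/\Phi]\to A[1/\Phi_J]$. It commutes with multiplication and division by roots in $\Phi_J$. It maps $A'=A[1/(\Phi\setminus\Phi_J)]$ into $A$, and it fixes $c^w_{uv}$. For each $y$ define the finite sum
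$$T_y=\sum_{a,z\in W_J}(-1)^z\,(\partial_x)_a\,\kappa(F_y(a,z))\,e^{\lambda+a\mu}\cdot z\psi .$$
A term vanishes at $0$ unless $(z\nu',\rho)\ge(\lambda+a\mu,\rho)$ for some $\nu'\in\supp\varphi$. By Lemma~\ref{lem:proper}, this leaves a finite set of triples $(a,z,y)$, which can be kept fixed as $\supp\varphi$ shrinks. Summing over $y$ gives
\begin{equation}\label{eq:loc}
c^w_{uv}\,h=\sum_{y\in W}T_y(0).
\end{equation}

\begin{lem}\label{lem:vanish}
Fix $y$. Suppose that a linear form is negative at $\lambda+a\mu-z\nu$ whenever $F_y(a,z)\ne0$. Then $T_y(0)=0$ if $\supp\varphi$ is close enough to $\nu$.
\end{lem}
\begin{proof}
After multiplication by a product of roots, $T_y$ is supported in a finite union of sets $\lambda+a\mu-z\supp\varphi$ with $F_y(a,z)\neq0$. By ($*$), it suffices to show that $T_y$ has compact support. Let $\cN_J=\bigoplus_{b\in W_J}A\partial_b$.

By \eqref{eq:billey}, $(ag_2\cdot\sigma_v)(y)=(-1)^v(y\cdot\sigma_{v^{-1}})(ag_2)$. As a function of $a\in W$ this belongs to $Z$. Hence
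$$\sum_a(\partial_x)_a\,(ag_2\cdot\sigma_v)(y)\,a\in\cN_J .$$
Next, the substitution $z=yb^{-1}$ gives
$$\sum_{z\in W}(-1)^z(zg_3\partial_w)_y\,z=(-1)^y\,y\,\iota(g_3\partial_w)\in\cN .$$
The part of this element supported on $W_J$ lies in $A'\cN_J$. Indeed, $\cN\subset\bigoplus_gA'\cN_Jg$, where $g$ runs over the minimal representatives of $W_J\backslash W$. To check this, note that $\cN_JA'\subset A'\cN_J$. For $t\in S$, either $g\partial_t=\partial_{t'}g$ with $t'\in J$, or $gt$ is again minimal and $g\partial_t=(g\alpha_t)^{-1}(g-gt)$ with $g\alpha_t\notin\Phi_J$. So the direct sum is stable under right multiplication by each $\partial_t$.

It follows that $\sum_{a,z\in W_J}(-1)^z(\partial_x)_aF_y(a,z)\,a\otimes z$ is an $A'$-linear combination of tensors $\partial_b\otimes\partial_{b'}$ with $b,b'\in W_J$. Applying $\kappa$ to its coefficients gives an $A$-linear combination of the same tensors. Thus $T_y$ is an $A$-linear combination of the compactly supported functions $e^\lambda\cdot\partial_be^\mu\cdot\partial_{b'}\psi$.
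\end{proof}

In case (I), the next statement is due to Brown and Kumar \cite{BrK}.

\begin{prop}\label{prop:necessary}
$\Gamma_n\subset C_n$.
\end{prop}
\begin{proof}
Let $n=2$, and suppose that a triangle satisfies $(\lambda,u\omega_s)+(\mu,v\omega_s)<(\nu,w\omega_s)$ for an index $(s;u,v;w)$. We may assume it is generic. Take $J=S$ and $g_1=g_2=g_3=1$. If $F_y(a,z)\ne0$, then \eqref{eq:support} and \eqref{eq:mono} give $(\lambda+a\mu-z\nu,y\omega_s)<0$. By Lemma~\ref{lem:vanish}, the right side of \eqref{eq:loc} vanishes for suitable $\varphi$. Hence $c^w_{uv}=0$.

If $n>2$ and $c^w_{u_1\dots u_n}\ne0$, there is a minimal coset representative $z$ with $c^z_{u_1\dots u_{n-1}}\ne0$ and $c^w_{zu_n}\ne0$. By induction we can add the corresponding inequalities for $(\lambda_1,\dots,\lambda_{n-1};\nu_{n-1})$ and $(\nu_{n-1},\lambda_n;\nu)$.
\end{proof}

\begin{prop}\label{prop:levi}
Let $J=S\setminus\{s\}$ and $u,v,w\in W^J$. Suppose that $(\lambda,\mu;\nu)\in\Gamma_2(W_J)$ and that $u\lambda$, $v\mu$, $w\nu$ are regular points of $\Delta$. Then $\ell(w)\le\ell(u)+\ell(v)$. If equality holds, then $c(\tau)=m(\tau)$ for $\tau=(s;u,v;w)$.
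\end{prop}
\begin{proof}
We may assume that $d\le0$ and that the triangle is generic. Take $(g_1,g_2,g_3)=(u^{-1},v^{-1},w^{-1})$.

Let $y\notin W_J$ and $F_y(a,z)\ne0$. By \eqref{eq:support} and \eqref{eq:mono},
$$(\lambda+a\mu-z\nu,y\omega)=(u\lambda,uy\omega)+(v\mu,va^{-1}y\omega)-(w\nu,wz^{-1}y\omega)<(\lambda+\mu-\nu,\omega)=0 .$$
The inequality is strict because $u\lambda$ is regular and $uy\omega\ne u\omega$. So these $y$ contribute nothing to \eqref{eq:loc} when $\supp\varphi$ is small.

Let $y\in W_J$. Since $w$ is minimal in its coset, \eqref{eq:support} forces $y=z$. Right invariance, \eqref{eq:billey} and $(\partial_w)_w=1/\sigma_w(w)$ give
$$F_z(a,z)=\Pi_u\,a(\Pi_v)/z(\Pi_w).$$
As $a$ and $z$ fix $\omega$, the image of this under $\kappa$ is the positive constant $m$ given by the formula for $m(\tau)$. Thus \eqref{eq:loc} reads $c^w_{uv}h=mh$. Since $h>0$, we get $c^w_{uv}=m>0$, and in particular $d=0$.
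\end{proof}

\section{The generalized triangle inequalities}

\subsection{Existence of polygons}

\begin{prop}\label{prop:sufficient}
If $p\in C_n$ and $\lambda_1,\dots,\lambda_n$ are spherical, then $p\in\Gamma_n$.
\end{prop}
\begin{proof}
We use induction on $|S|$; the case $S=\emptyset$ is trivial. Call $p$ \emph{tight} if $L_\tau(p)=0$ for some $\tau\in\cL_n$. A tight point lies in $\Gamma_n$ by Corollary~\ref{cor:ineq}(2), the induction hypothesis and Lemma~\ref{lem:fold}.

\emph{Case 1: $W$ is finite.} The components of $p$ in $Q^\perp$ play no role, so assume $V=Q$. Then $C_n$ is a pointed polyhedral cone. By Corollary~\ref{cor:convex}, it suffices to show that its extreme rays are tight. A ray which is not tight is an extreme ray of $\Delta^{n+1}$, so it has only one nonzero entry. Apply Corollary~\ref{cor:ineq}(1). If that entry is $\nu$, the trivial tuple gives $-\nu\in Q_+$. If it is $\lambda_j$, the tuple with $u_j=w=w_0$ and all other entries $1$ gives $w_0\lambda_j\in Q_+$. Both are impossible, since positive definiteness implies $Q_+\cap(-\Delta)=0$.

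\emph{Case 2: $W=W_J\times W_{J'}$ is reducible.} Write $\sum\lambda_j-\nu=\gamma+\gamma'$ with $\gamma\in Q_J$ and $\gamma'\in Q_{J'}$. By Corollary~\ref{cor:ineq}(1), the point $(\lambda_1,\dots,\lambda_n;\sum\lambda_j-\gamma)$ lies in $C_n(W_J)$, and similarly for $J'$. Induction gives two polygons. They differ from the unfolded path with velocities $\lambda_j$ by paths in $Q_J$ and in $Q_{J'}$. Adding both differences to the unfolded path gives a folded polygon with side lengths $p$.

\emph{Case 3: $W$ is infinite and irreducible.} Fix the $\lambda_j$, and let $K$ be the set of $\nu$ with $(\lambda_1,\dots,\lambda_n;\nu)\in C_n$. It is a closed convex subset of $\Delta\cap(\sum\lambda_j-Q_+)$, so it contains no line. By Klee's theorem \cite{Kl}, $K$ is the convex hull of its extreme points and extreme half-lines. By Corollary~\ref{cor:convex}, it suffices to treat these.

Suppose that $\nu\in K$ is not tight. Its stabilizer $W_I$ is finite by Corollary~\ref{cor:ineq}(3). By Proposition~\ref{prop:local}, $K$ coincides with $\Delta\cap(\nu+Q)$ near $\nu$. So the smallest face of $K$ containing $\nu$ has direction $Q\cap Q_I^\perp$, of dimension $|S|-|I|\ge1$. In particular, all extreme points are tight.

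If this $\nu$ lies on an extreme half-line, then $|I|=|S|-1$. The endpoint $\nu_0$ of the half-line is an extreme point, so it is realized by a polygon. The vector $\beta=\nu_0-\nu$ is orthogonal to $Q_I$. It lies in $Q_+\cap(-\Delta)$, because the whole half-line lies in $K$. Proposition~\ref{prop:ray} now gives a polygon ending at $\nu$.
\end{proof}

\subsection{The boundary of $\Gamma_n(W)$}

Let $\cB_n$ be the set of indices $\tau$ for which there is a regular $p\in\Delta^{n+1}$ with $\tau^{-1}p\in\Gamma_n(W_J)$. This definition involves only lengths and the cones of smaller rank, and no structure constants of $W$.

\begin{lem}\label{lem:chain}
If $\tau\in\cB_n$, then $c(\tau)=m(\tau)$; in particular $\cB_n\subset\cL_n$. Moreover, there are $w_1=u_1,w_2,\dots,w_n=w$ such that $\tau_j=(s;w_{j-1},u_j;w_j)\in\cB_2$ for $2\le j\le n$.
\end{lem}
\begin{proof}
Let $\nu_j'\in\cT^\circ$ be the vertices of a $W_J$-polygon with side lengths $\tau^{-1}p$, where $p$ is regular. Translate its Hecke paths by a small vector of $\Delta_J$ outside countably many hyperplanes. Then $p$ stays regular, no $\nu_j'$ lies on a wall of $W$, and each form $(\nu_j',\cdot)$ is injective on $W\omega_s$.

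Write $\nu_j'=w_j^{-1}\nu_j$ with $\nu_j$ regular in $\Delta$. Then $w_j\in W^J$, $w_1=u_1$ and $w_n=w$. Proposition~\ref{prop:levi} gives $\ell(w_j)\le\ell(w_{j-1})+\ell(u_j)$. Since $\ell(w)=\sum\ell(u_j)$, these are all equalities. So $\tau_j\in\cB_2$ and $c(\tau_j)=m(\tau_j)$.

Now $c(\tau)$ is the sum of the products $\prod_jc^{z_j}_{z_{j-1}u_j}$ over all sequences $z_1=u_1,\dots,z_n=w$ in $W^J$. For a nonzero product, Proposition~\ref{prop:necessary} gives
$$(\nu_j,z_j\omega_s)\le(\nu_{j-1},z_{j-1}\omega_s)+(\lambda_j,u_j\omega_s).$$
These inequalities add up to $0\le L_\tau(p)$, which is an equality. So each is an equality, and $(\nu_j,z_j\omega_s)=\sum_{i\le j}(\lambda_i,u_i\omega_s)=(\nu_j,w_j\omega_s)$. By injectivity $z_j=w_j$. Hence $c(\tau)=\prod m(\tau_j)=m(\tau)$.
\end{proof}

We can now state the main theorem in full.

\begin{thm}\label{thm:main}
Let $W$ be a Coxeter group realized as in \textup{(I)} or \textup{(II)}.
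\begin{enumerate}
\item $\Gamma_n(W)$ is a convex cone with closure $C_n(W)$. It contains every $p\in C_n(W)$ with $\lambda_1,\dots,\lambda_n$ spherical, and it is polyhedral near each such point.
\item We have
$$C_n(W)=\{p\in\Delta^{n+1}\cap E_n:\ L_\tau(p)\ge0\text{ for all }\tau\in\cB_n\}.$$
In particular, the inequalities with $c(\tau)=m(\tau)$ suffice.
\item The map $\tau\mapsto C_n\cap\{L_\tau=0\}$ is a bijection from $\cB_n$ onto the set of codimension one faces of $C_n$ that contain regular points.
\end{enumerate}
For finite $W$, including $H_3$ and $H_4$, the cone $\Gamma_n(W)=C_n(W)$ is thus polyhedral, and the inequalities indexed by $\cB_n$ are irredundant.
\end{thm}
\begin{proof}
(1) The point $p_0=(\rho,\dots,\rho;n\rho)\in\Gamma_n$ is regular. For $p\in C_n$ and $\epsilon>0$, the point $p+\epsilon p_0$ is a regular point of $C_n$. The claims now follow from Corollaries~\ref{cor:convex} and \ref{cor:ineq}(3) and Propositions~\ref{prop:necessary}, \ref{prop:sufficient} and \ref{prop:local}.

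(2) If $\tau\in\cL_n$ and $L_\tau$ vanishes at a regular point of $C_n$, then $\tau\in\cB_n$. This follows from Corollary~\ref{cor:ineq}(2) and part (1) for $W_J$. Let $p\in\Delta^{n+1}\cap E_n$ lie outside $C_n$, and let $q$ be the last point of the segment $p_0p$ in $C_n$. Since $q\ne p$, it is regular. By Proposition~\ref{prop:local}, some $L_\tau$ with $\tau\in\cL_n$ vanishes at $q$ and is negative beyond it. Then $\tau\in\cB_n$ and $L_\tau(p)<0$. Lemma~\ref{lem:chain} gives the rest.

(3) For any $J\subset S$, the cone $\Gamma_n(W_J)$ spans $E_n(W_J)$. Indeed, it contains the side lengths of the unfolded polygons. It also contains $(\rho,\dots,\rho;n\rho-\epsilon\alpha_t)$ for $t\in J$ and small $\epsilon>0$, as one sees by letting the second side start with velocity $t\rho$. By convexity, its interior in $E_n(W_J)$ is dense in it. So for $\tau\in\cB_n$, Lemma~\ref{lem:fold} shows that $\Gamma_n$ contains a nonempty open set of regular points of the hyperplane $\{L_\tau=0\}$.

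Conversely, a codimension one face with a regular point has one in its relative interior. By Proposition~\ref{prop:local}, some $L_\tau$ with $\tau\in\cL_n$ vanishes there. Then $\tau\in\cB_n$, and $\tau$ defines that face.

Finally, suppose $L_\tau=rL_{\tau'}$ on $E_n$ with $r>0$. Evaluating at $(0,\dots,0;\beta)$ for $\beta\in Q$ shows that $w\omega_s-rw'\omega_{s'}$ is $W$-invariant. Applying $\theta$, which commutes with invariant translations, gives $s=s'$, $r=1$ and $w=w'$. Evaluating at $(\lambda_1,\dots,\lambda_n;\sum\lambda_j)$ then gives $u_j=u_j'$.
\end{proof}

\begin{rem}\label{rem:rank2}
Let $W$ be dihedral of order $2q$, realized as in (II). Put $[k]=\sin(k\pi/q)/\sin(\pi/q)$ and $[k]!=[1]\cdots[k]$. For an index $\tau$ let $k_j=\ell(u_j)$ and $k_0=q-1-\ell(w)$. The Chevalley formula and $[k]=[q-k]$ give
$$c(\tau)=m(\tau)^{-1}=\frac{[q-1]!}{[k_0]!\,[k_1]!\cdots[k_n]!}.$$
By strict concavity of $\log\sin$, this equals $1$ exactly when at most two of $k_0,\dots,k_n$ are nonzero. The corresponding inequalities are the weak triangle inequalities for $(\lambda_1,\dots,\lambda_n,-w_0\nu)$. So in rank 2 our cone is the cone of side lengths of $(n+1)$-gons in a thick building found in \cite{RC,BeK}. For general $W$ in case (II), we have proved that $c(\tau)=m(\tau)$ is necessary for $\tau\in\cB_n$, but not that it is sufficient.
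\end{rem}

\subsection{Tensor products}

We now prove Theorem~\ref{thm:KM}. We are in case (I), with $V=\mathfrak h_{\mathbb R}^*$, and $\omega_s$ corresponds to $x_P$. By the definition of the Belkale--Kumar product \cite[Section 7]{BrK}, the coefficient in (b) equals $c(\tau)$ if
\begin{equation}\label{eq:BK}
\sum_{\alpha\in\Phi(w)}(\alpha,\omega_s)=\sum_j\sum_{\alpha\in\Phi(u_j)}(\alpha,\omega_s),
\end{equation}
and it is zero otherwise.

\begin{lem}\label{lem:one}
In case \textup{(I)}, every $\tau\in\cB_n$ satisfies $c(\tau)=1$ and \eqref{eq:BK}.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:chain} we may assume $\tau=(s;u,v;w)\in\cB_2$. We use Ressayre's version of Kleiman's theorem \cite[Section 4.2]{Re2}. It states that the cell $BwP/P$, the cell $B^-uP/P$ and a suitable translate of $B^-vP/P$ meet in exactly $c(\tau)$ points. At each of them, the tangent space of the first cell maps isomorphically onto the direct sum of the normal spaces of the other two. Since $c(\tau)=m(\tau)>0$, there is such a point, and $c(\tau)\ge1$.

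As in \cite{BK,Re2}, filter $\mathfrak g/\mathfrak p$ by the sums of the root spaces $\mathfrak g_{-\alpha}$ with $(\alpha,\omega_s)\le k$. This filtration is $P$-stable, so it gives a $G$-invariant filtration of the tangent spaces of $G/P$. Put $n_k(y)=\#\{\alpha\in\Phi(y):(\alpha,\omega_s)\le k\}$. The $k$-th step meets the tangent space of the first cell in dimension $n_k(w)$. Its images in the two normal spaces have dimensions $n_k(u)$ and $n_k(v)$. Hence $n_k(w)\le n_k(u)+n_k(v)$ for all $k$.

Arrange the factors of the numerator and of the denominator of $m(\tau)$ in increasing order. These inequalities say that each factor of the numerator is at most the corresponding factor of the denominator. Thus $m(\tau)\le1\le c(\tau)$. Since $c(\tau)=m(\tau)$, both equal $1$ and the two lists of factors agree. This gives \eqref{eq:BK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KM}]
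Let $p=(\lambda_1,\dots,\lambda_n;\nu)$. Littelmann's rule \cite{Li1} states that $L(\nu)$ occurs in $\bigotimes L(\lambda_j)$ if and only if $p$ is realized by a folded polygon whose Hecke paths are translates of LS paths. So (a) implies $p\in\Gamma_n$.

Conversely, let $p\in\Gamma_n$, and fix the velocities of a polygon realizing it. The durations of the pieces are subject to linear equations and inequalities with rational coefficients, so they can be chosen rational. A suitable integer dilation then turns all sides into translates of LS paths. Thus (a) is equivalent to $p\in\Gamma_n$.

By Lemma~\ref{lem:one}, the set of indices in (b) contains $\cB_n$, and it is contained in $\cL_n$. By Theorem~\ref{thm:main}, (b) is equivalent to $p\in C_n$, and hence to (a) when the $\lambda_j$ are spherical.

If all proper subdiagrams have finite type, then every dominant weight which is not $W$-invariant is spherical. So the conjecture holds in that case.

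Otherwise there is a connected $J\subsetneq S$ of infinite type. By \cite[Theorem 4.3]{Kac}, there is a nonzero $\beta\in\sum_{t\in J}\mathbb Z_{\ge0}\alpha_t$ with $-\beta\in\Delta$. Let $\Lambda$ be the fundamental weight of a node outside $J$, and put
$$p=(\Lambda,\dots,\Lambda;\,n\Lambda-\beta).$$
Its entries are dominant integral, and none is $W$-invariant. For $\tau\in\cL_n$, Proposition~\ref{prop:necessary} and \eqref{eq:mono} give
$$L_\tau(p)=L_\tau(\Lambda,\dots,\Lambda;n\Lambda)+(\beta,w\omega_s)\ge(\beta,\omega_s)\ge0 .$$
So (b) holds. But the generators $f_t$ with $t\in J$ kill the highest weight vector of $L(N\Lambda)$. Therefore $N(n\Lambda-\beta)$ is not a weight of $L(N\Lambda)^{\otimes n}$ for any $N$, and (a) fails.
\end{proof}

\end{document}
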